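\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\uf}{\mathfrak u}
\newcommand{\ve}{\varepsilon}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Rae}{\R_{\mathrm{an,exp}}}

\title{Periods for definable flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

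\begin{document}
\maketitle

\begin{abstract}
We consider flat connections of any rank, on manifolds of any dimension, whose coefficients are definable in an o-minimal structure and bounded by a power of a gauge $\rho$. We prove that their de Rham cohomology with moderate growth and their rapid decay homology are finite-dimensional, and that period integrals put them in perfect duality. For $\Rae$ and similar structures, moderate growth means polynomial growth in $\rho$. For an arbitrary o-minimal structure, the exponent may contain powers of an iterated logarithm of $\rho$, of any prescribed depth. No formal classification is used. For algebraic connections we obtain Hien's duality without resolving turning points, and on compactifications which need not be good.
\end{abstract}

\section{Introduction}

Let $(E,\nabla)$ be a flat algebraic connection on a smooth variety $U$ over a subfield $k\subset\C$. Its periods are the integrals of closed $E$-valued forms over cycles carrying flat sections of the dual bundle. If the singularities at infinity are regular, compact cycles suffice to separate the de Rham classes \cite{De}. Otherwise one must also admit cycles which run to infinity where their coefficients decay rapidly. This leads to a pairing
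\begin{equation}\label{eq:classical}
\big(H^q_{dR}(U;E,\nabla)\otimes_k\C\big)\otimes H_q^{\rd}(U^{\rm an};E^\vee,\nabla^\vee)\longrightarrow\C .
\end{equation}
S.~Bloch and H.~Esnault \cite{BE} proved that it is perfect for curves. M.~Hien \cite{H1} did so for surfaces, assuming a conjecture of C.~Sabbah \cite{Sa} on good formal structures. The conjecture and its higher-dimensional form were established by T.~Mochizuki \cite{Mo} and K.~Kedlaya \cite{Ke}, and Hien \cite{H2} deduced that \eqref{eq:classical} is perfect in all dimensions. This is the theorem we extend.

The duality has since been revisited in several ways. P.~Hepler and A.~Hohl \cite{HH} treat it by means of the irregular Riemann--Hilbert correspondence of \cite{DK}. J.~Fres\'an, C.~Sabbah and J.-D.~Yu \cite{FSY} give a $C^\infty$ framework in which the local Poincar\'e lemma and local duality are hypotheses, satisfied by good meromorphic connections. B.~Snodgrass \cite{Sn} extends the theory to singular varieties for a class of connections pulled back from $\mathbb G_m$. Semialgebraic chains for exponential periods appear in \cite{CHH}, and a tempered de Rham theorem with trivial coefficients on Nash manifolds in \cite{AG}. For irregular connections of general rank, these approaches rest on the normal form of a meromorphic connection.

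We show that the duality holds far outside the meromorphic category. Let $M$ be a real manifold with a proper function $\rho$, and let the coefficients of $\nabla$ be definable in an o-minimal structure and bounded by a power of $\rho$. They may involve logarithms, irrational powers or flat functions such as $e^{-1/x}$. They need not be holomorphic, or even smooth. Our main result, Theorem \ref{thm:main}, says that the period pairing
\[
H^q_{dR,\md}(M;E,\nabla)\otimes H_q^{\rd}(M;E^\vee,\nabla^\vee)\longrightarrow\C
\]
is a perfect pairing of finite-dimensional spaces. The homology is formed with finite definable chains. Growth is polynomial in $\rho$ for the structures obtained by adding $\exp$ to a polynomially bounded one which defines $\exp|_{[0,1]}$, such as $\Rae$. For all o-minimal structures the theorem holds with the growth $\rho^{N(\log\cdots\log\rho)^N}$, where the number of logarithms can be prescribed at will.

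In \cite{H1} it is considered likely that rapid decay chains on a compactification which is not good fail to detect the de Rham cohomology. Corollary \ref{cor:alg} shows that, when definable chains are used, they give exactly its dual on every normal crossing compactification.

The main difficulty is that no formal classification is available for our coefficients. We replace it by Theorem \ref{thm:dec}: on the pieces of a finite definable partition of $M$, there are bases of flat sections which are orthogonal up to moderate factors. To prove it, we fibre $M$ by curves. Along each curve, a form of the Hukuhara--Turrittin reduction and an argument in the style of N.~Levinson \cite{Le} split the flat sections according to their growth. This splitting depends on the curve, but flatness makes the dependence very weak. By induction on the dimension, we can then replace it by a constant splitting. Two ideas come from elsewhere. We work at one ultrafilter of definable sets at a time and conclude by compactness, as Kedlaya does with valuations. We also regard a flat bundle as a family of norms on a fixed vector space, as in \cite{KNPS}.

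Section \ref{sec:per} contains the definitions and statements, Section \ref{sec:dec} the decomposition theorem, and Section \ref{sec:glob} the proof of the duality. The results on ordinary differential equations are proved in the appendix.

\medskip\noindent
{\bf Notational convention.} We fix an o-minimal expansion $\cS$ of the real field which defines $\exp$. By \cite{Sp}, every o-minimal expansion of the real field is contained in such a structure. Definable means definable in $\cS$ with parameters. Cell decomposition, triangulation and their uniformity in definable families \cite{vdD} are used freely.

\section{Rapid decay homology and periods}\label{sec:per}

\subsection{The geometric situation}\label{sec:geom}

For a definable open set $\Omega\subset\R^m$ put
\[
\rho(x):=3+|x|+\operatorname{dist}(x,\R^m\smallsetminus\Omega)^{-1}.
\]

\begin{definition}
A {\bf gauged manifold} is a definable $C^1$-submanifold $M$ of such an $\Omega$, with a definable $C^1$-retraction $\pr:\Omega\to M$ for which $\rho\circ\pr$ and $|d\,\pr|$ are bounded by a power of $\rho$. The proper function $\rho|_M$ is its {\bf gauge}.
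\end{definition}

One may take $M=\Omega$. Every definable $C^2$-submanifold of positive codimension is also an example: take for $\Omega$ a tube whose radius is a sufficiently small definable $1$-Lipschitz function, and for $\pr$ the nearest point projection. Thinner tubes give larger gauges.

Let $(E,\nabla)$ be a flat complex vector bundle of rank $n$ on $M$ with a Hermitian metric of class $C^1$.

\begin{definition}
The connection is {\bf admissible} if $M$ has a finite definable open cover on whose members $E$ has orthonormal $C^1$-frames with definable connection matrices, bounded by a power of $\rho$.
\end{definition}

The bound can always be achieved by shrinking the cover and enlarging the gauge. The dual of an admissible connection is admissible. We write $L$ for the local system of flat sections of $E^\vee$. There is an $N_0$ such that, for all non-zero local sections $\ve$ of $L$,
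\begin{equation}\label{eq:lip}
\log|\ve|\ \text{ and }\ \log\rho\ \text{ have local Lipschitz constant at most }\rho^{N_0}.
\end{equation}

Growth is measured by the weights
\[
w_N:=\rho^{N\kappa^N},\qquad \ell_N:=\log w_N\qquad(N\ge1),
\]
in one of the following two cases.
\begin{itemize}
\item[(A)] $\kappa=1$, and $\cS$ is generated by $\exp$ and a polynomially bounded o-minimal structure $\cS_0$ which defines $\exp|_{[0,1]}$. Examples are $\R_{\exp}$, $\Rae$ and the structures studied in \cite{DS}.
\item[(B)] $\cS$ is arbitrary, and $\kappa=\log^{[e]}\rho$ for some fixed integer $e\ge1$. Here $\log^{[e]}$ is the $e$-th iterate of $r\mapsto1+\log r$.
\end{itemize}
Note that $w_Nw_{N'}\le w_{N+N'}$. Replacing $\rho$ by a power of $\rho$ gives an equivalent system of weights. A quantity is {\bf moderate} if it is bounded by some $w_N$.

Let $\cA^q(M)$ be the space of continuous $E$-valued $q$-forms $\omega$ such that the weak differential $\nabla\omega$ is continuous, and both $\omega$ and $\nabla\omega$ are moderate. In flat frames these are regular forms in the sense of \cite[Ch.~III]{Wh}, so they can be pulled back by $C^1$-maps. We put
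\[
H^q_{dR,\md}(M;E,\nabla):=H^q(\cA^\bullet(M)).
\]

\subsection{Definition of rapid decay homology}\label{sec:chains}

For the proof we need chains on any locally closed definable set $Z$ with a continuous definable map $f:Z\to M$. The pull-backs of $L$, of its norm and of the weights keep their names.

A {\bf definable $q$-chain} on $Z$ is a finite sum of terms $\sigma\otimes\ve$. Here $\sigma\subset Z$ is an oriented $q$-cell, that is, a set definably homeomorphic to $(0,1)^q$, and $\ve\in\Gamma(\sigma,L)$. The symbol is linear in $\ve$, changes sign with the orientation, and is additive under finite definable subdivisions of $\sigma$, pieces of smaller dimension being discarded. The boundary $\partial$ is computed in a triangulation, keeping only the faces which lie in $Z$. Chains can be pushed forward by continuous definable maps which are proper on their support. This is the construction of \cite[\S9.2]{KS}, with definable sets in place of subanalytic ones.

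\begin{definition}
Put $\|\sigma\otimes\ve\|_N:=\sup_\sigma w_N|\ve|$. The terms for which all these numbers are finite generate the complex $C^{\rd}_\bullet(Z)$ of {\bf rapid decay chains}. Its homology for $Z=M$ is the {\bf rapid decay homology} $H_\bullet^{\rd}(M;E^\vee,\nabla^\vee)$.
\end{definition}

The boundary preserves rapid decay because the norm and the weights are continuous.

\begin{definition}
A linear form $u$ on $C_q^{\rd}(Z)$ is a {\bf moderate cochain} if there is an $N$ such that every definable family $\cF$ of $q$-cells admits a constant $C_\cF$ with
\begin{equation}\label{eq:cochain}
|u(\sigma\otimes\ve)|\le C_\cF\,\|\sigma\otimes\ve\|_N\qquad(\sigma\in\cF).
\end{equation}
The space of moderate cochains is denoted by $C^q_{\md}(Z)$.
\end{definition}

Call a linear map $T$ between groups of chains {\bf controlled} if for every $N$ there is an $N'$ with the following property. For each definable family $\cF$ there are a definable family $\cF'$ and a constant $C$ such that, for $\sigma\in\cF$, the chain $T(\sigma\otimes\ve)$ is a sum of at most $C$ terms $\sigma'\otimes\ve'$ with
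\begin{equation}\label{eq:control}
\sigma'\in\cF',\qquad\|\sigma'\otimes\ve'\|_N\le C\,\|\sigma\otimes\ve\|_{N'}.
\end{equation}
The transpose of a controlled map preserves moderate cochains.

By uniformity of triangulation in families, $\partial$ is controlled, so $C^\bullet_{\md}(Z)$ is a complex. The operator $c\mapsto c\cap Y$, which cuts out the part of a chain lying in a definable set $Y$, is controlled too. For the same reason, the prism operator of a definable homotopy is controlled as soon as it satisfies the norm estimate in \eqref{eq:control}.

For a rapid decay chain $c$, the tails $c\cap\{\rho>R\}$ consist of boundedly many cells from one definable family, and all their norms tend to $0$. Hence a moderate cochain on $M$ is determined by its values on compactly supported chains. Conversely, a linear form on compactly supported chains which satisfies \eqref{eq:cochain} extends to a moderate cochain, by summation over the shells $2^i\le\rho<2^{i+1}$.

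\subsection{The pairing and statement of the main result}

If $\sigma\subset M$ runs through a definable family of $q$-cells, the volume of $\sigma\cap\{\rho\le R\}$ is $O(R^q)$ uniformly, by the Cauchy--Crofton formula. Therefore each $\omega\in\cA^q(M)$ defines a moderate cochain
\[
\sigma\otimes\ve\longmapsto\int_\sigma\langle\ve,\omega\rangle,
\]
and the integrals converge absolutely.

Stokes' formula holds for smooth forms on compact definable simplices \cite{Hu}. It extends to our forms by pulling them back to $\Omega$ and mollifying. It then holds for all rapid decay chains, since both of its sides are moderate cochains. Thus integration is a morphism of complexes
\begin{equation}\label{eq:int}
\cA^\bullet(M)\longrightarrow C^\bullet_{\md}(M),
\end{equation}
and it induces the {\bf period pairing}.

\begin{theorem}[Global duality]\label{thm:main}
Let $(E,\nabla)$ be an admissible flat connection on a gauged manifold $M$. In both cases {\rm(A)} and {\rm(B)}, and for every $q$, the period pairing
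\[
H^q_{dR,\md}(M;E,\nabla)\otimes_\C H_q^{\rd}(M;E^\vee,\nabla^\vee)\longrightarrow\C
\]
is perfect, and both spaces have finite dimension.
\end{theorem}

Now let $(E,\nabla)$ be a flat algebraic connection on a smooth quasi-projective variety $U$ over $k\subset\C$. Let $X$ be any smooth projective compactification for which $D=X\smallsetminus U$ has normal crossings, and let $\widetilde X$ be the real oriented blow-up along $D$. Let $\mathcal C^{\rd}_{\widetilde X}$ be the complex of sheaves on $\widetilde X$ whose term of degree $-q$ consists of the germs of $\Rae$-definable $q$-chains on $U^{\rm an}$ with coefficients in $L$ decaying faster than all powers of the distance to $D$.

\begin{corollary}\label{cor:alg}
Whether or not $(X,D)$ is good for $(E,\nabla)$, integration gives a perfect pairing
\[
\big(H^q_{dR}(U;E,\nabla)\otimes_k\C\big)\otimes_\C\mathbb H^{-q}(\widetilde X,\mathcal C^{\rd}_{\widetilde X})\longrightarrow\C .
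\]
\end{corollary}

\begin{remark}
{\bf i)} For good $(X,D)$ the homology in the corollary is canonically isomorphic to that of \cite{H1,H2}, since integration makes both dual to the same space. Those papers use piecewise smooth chains. We make no claim about non-definable smooth chains on compactifications which are not good.

\noindent{\bf ii)} A simple example beyond the meromorphic theory is the equation $y''=(z^{\sqrt2}\log z)\,y$ on the half-plane $\operatorname{Re}z>1$. It is admissible for $\Rae$.

\noindent{\bf iii)} Definability cannot be replaced by bounds on derivatives. Take $M=\R$ and $\nabla=d+d\varphi$ with $\varphi=x\sin x$. Then $L=\C e^\varphi$ and $H_1^{\rd}=0$. Put $x_j=2\pi j-\pi/2$. The sequence $\int_{x_j}^{x_{j+1}}e^\varphi\omega$ tends to $0$ if $\omega=\nabla u$ with $u$ moderate. On the other hand, bounded forms $\omega$ produce all the sequences $e^{\theta x_j}$ with $0<\theta<1$. So $H^1_{dR,\md}$ has infinite dimension.

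\noindent{\bf iv)} We do not prove the theorem with $\kappa=1$ for every o-minimal structure. The restriction on $\cS$ in case (A) is used only in Proposition \ref{prop:margin}.
\end{remark}

\section{Asymptotic decomposition}\label{sec:dec}

We write $a\lesssim b$ if $a\le w_Nb$ for an $N$ independent of all variables involved. We write $a\approx b$ if also $b\lesssim a$. A basis $\ve_1,\dots,\ve_n$ of sections of $L$ over a set is {\bf $N$-orthogonal} if, at every point of the set,
\[
\max_i|c_i\ve_i|\le w_N\Big|\sum_ic_i\ve_i\Big|\qquad\text{for all }c\in\C^n .
\]

\subsection{Bands and the decomposition theorem}

A {\bf band} is a cell $W=\{(s,t)\mid s\in B,\ \alpha(s)<t<\beta(s)\}$ with a continuous definable map $f:W\to M$, of class $C^1$ in $t$, such that
\[
\rho\text{ is non-decreasing in }t,\qquad|\partial_tf|\le1,\qquad|t|\le m\rho .
\]
It is a {\bf level band} if $\rho$ does not depend on $t$. A {\bf sub-band} is a cell of the same form contained in $W$, possibly over a smaller base. Since $W$ is contractible, we regard $L$ as a fixed vector space with norms $|\cdot|_{s,t}$. We say that $v\in L$ has {\bf rate} $g$ if
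\begin{equation}\label{eq:rate}
|v|_{s,t'}\approx\exp\Big(\int_t^{t'}g(s,\tau)\,d\tau\Big)\,|v|_{s,t}\qquad(t\le t'),
\end{equation}
where the weights are evaluated at $(s,t')$.

\begin{theorem}[Decomposition]\label{thm:dec}
Let $f:Z\to M$ be definable and $\dim Z=d\ge1$. Then $Z$ is the disjoint union of a definable set of dimension $<d$ and finitely many sets, each definably homeomorphic over $M$ to a band $W$ with the following properties.
\begin{enumerate}
\item $W$ is a level band, or its base is a point.
\item For some $N$, there is an $N$-orthogonal basis of $L$ over $W$. Each of its members has a rate which is definable, continuous and of constant sign.
\end{enumerate}
\end{theorem}

The induction requires the following version with parameters. We will prove the two statements together.

\begin{proposition}\label{prop:param}
Let $Z$ be the total space of a definable family of sets $Z_\lambda$ of dimension $\le d$, and let $f:Z\to M$ be definable. There are an $N$ and a finite partition of $Z$ into cells $Z'$, on which $f$ is continuous, such that $L$ has an $N$-orthogonal basis over every $Z'_\lambda$.
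\end{proposition}

The basis may depend on $\lambda$ in an arbitrary way. What matters is that $N$ is uniform and that the number of parameters is unrestricted.

\subsection{Germs at an ultrafilter}\label{sec:germs}

Let $\uf$ be an ultrafilter of definable subsets of a band $W$. A statement holds {\bf near} $\uf$ if it holds on a member of $\uf$. We call $\uf$ {\bf generic} if none of its members has finite fibres over $B$. Then each member contains a sub-band belonging to $\uf$. In this subsection and the next, $\uf$ is generic and $\rho$ is unbounded on each of its members.

The germs near $\uf$ of real definable functions form a real closed field. Let $K$ be its algebraic closure, the field of complex-valued germs. It carries the derivation $\partial_t$. The bounded germs and the moderate germs form valuation rings $\cO\subsetneq\cP$ of $K$.

Let $\cI\subset K$ be the $\cO$-module of germs $g$ such that, on some sub-band in $\uf$ with lower end $\alpha$, and for some $N$,
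\[
\int_{\alpha(s)}^t|g(s,\tau)|\,d\tau\le\ell_N(s,t).
\]
It has the following properties:
\begin{equation}\label{eq:I}
\rho^{-2}\in\cI,\qquad\partial_th\in\cI\ \text{ if }|h|\le\ell_N,\qquad\partial_th/h\in\cI\ \text{ if }h\in\cP^\times .
\end{equation}
The first follows from $|t|\le m\rho$. The second holds because the real and imaginary parts of $h$ are monotone in $t$ near $\uf$. The third follows by applying the second to $\log|h|$ and to $h/|h|$.

The next two propositions are proved in the appendix.

\begin{proposition}[Splitting along the fibres]\label{prop:fibre}
There are a sub-band in $\uf$ and moderate real definable functions $g_1>\dots>g_r$ on it, with $g_a-g_{a+1}\notin\cI$, such that for every $s$ in its base there is a decomposition
\[
L=V_1(s)\oplus\dots\oplus V_r(s)
\]
with the following properties. The dimensions of the summands do not depend on $s$. The projectors satisfy $|\pi_a(s)|_{s,t}\lesssim1$. The vectors of $V_a(s)$ satisfy \eqref{eq:rate} with $g=g_a$ on the fibre over $s$, uniformly in $s$.
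\end{proposition}

\begin{proposition}[Margins]\label{prop:margin}
Let $W_0\in\uf$ be a level band with ends $\alpha_0,\beta_0$. Let $g>0$ be a moderate definable function on $W_0$ with $g\notin\cI$. Then there are sub-bands $W_1,W_2,\ldots\in\uf$ of $W_0$, all taken from one definable family, whose ends $\alpha_\nu,\beta_\nu$ satisfy
\[
\int_{\alpha_0(s)}^{\alpha_\nu(s)}g\,dt\ge\ell_\nu(s),\qquad\int_{\beta_\nu(s)}^{\beta_0(s)}g\,dt\ge\ell_\nu(s)
\]
for all $s$ in the base of $W_\nu$.
\end{proposition}

\subsection{Construction of a constant splitting}

Suppose now that the base $B$ is the total space of a definable family $B_\lambda$. Call a sub-band $W'$ {\bf split} if, for some $N$ and every $\lambda$, there is an $N$-orthogonal basis over $W'_\lambda$ each of whose members has a rate taken from a fixed finite set of definable functions.

\begin{lemma}\label{lem:key}
Let $W$ be a level band with $\dim B_\lambda\le d-1$ for all $\lambda$. Assume Proposition \ref{prop:param} for $d-1$. Then $\uf$ contains a split sub-band.
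\end{lemma}

\begin{proof}
We use the notation of Proposition \ref{prop:fibre}. The main task is to find a sub-band $W'\in\uf$ and complementary projectors $Q_1,\dots,Q_r$ of $L$, depending only on $\lambda$, such that
\begin{equation}\label{eq:Q}
|Q_a-\pi_a(s)|_{s,t}\le\tfrac12\qquad\text{on }W'_\lambda .
\end{equation}
For $r=1$ take $Q_1=1$. In Steps 1 to 4 we assume $r\ge2$.

\medskip\noindent
{\em Step 1. Four sections.} Put $\delta:=\min_a(g_a-g_{a+1})$, so that $\delta\notin\cI$. Proposition \ref{prop:margin} provides a sub-band $W_0\in\uf$ whose closed fibres $\alpha_0\le t\le\beta_0$ lie in the sub-band of Proposition \ref{prop:fibre}. Apply it again, to $W_0$ and $\delta$. This gives sub-bands $W_\nu$ with bases $B_\nu$ and sections
\[
\alpha_0<\alpha_\nu<\beta_\nu<\beta_0 .
\]

Apply the induction hypothesis to the maps $s\mapsto f(s,\alpha_\nu(s))$ and $s\mapsto f(s,\beta_\nu(s))$. In doing so, add to $\lambda$ the parameter of the definable family from which the $W_\nu$ are taken. After shrinking the $B_\nu$, still with $W_\nu\in\uf$, we reach the following situation. The sets $B_{\nu,\lambda}$ are cells from one definable family, and the four sections are continuous on them. Over each $B_{\nu,\lambda}$ there is a basis $(e_i)$ of $L$ which is $N$-orthogonal along $\alpha_\nu$, and another one which is $N$-orthogonal along $\beta_\nu$.

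Here $N$ is independent of $\nu$ and $\lambda$. The same will be true of all the weights implied by $\lesssim$ in Steps 2 and 3.

Fix $a<r$ and put
\[
V^+(s):=\bigoplus_{b\le a}V_b(s),\qquad V^-(s):=\bigoplus_{b>a}V_b(s),\qquad h:=\dim V^+(s).
\]
Let $\pi(s)$ be the projector onto $V^+(s)$ along $V^-(s)$. For $t\le t'$, let $\theta_1\ge\dots\ge\theta_n$ be the singular values of the identity map from $(L,|\cdot|_{s,t})$ to $(L,|\cdot|_{s,t'})$. By Proposition \ref{prop:fibre} and the min-max principle, $\theta_h\approx\exp\int_t^{t'}g_a$ and $\theta_{h+1}\approx\exp\int_t^{t'}g_{a+1}$. Hence
\begin{equation}\label{eq:dich}
\begin{gathered}
|v|_{s,t'}\gtrsim\theta_h|v|_{s,t}\ \text{ on }V^+(s),\qquad
|v|_{s,t'}\lesssim\theta_{h+1}|v|_{s,t}\ \text{ on }V^-(s),\\
\theta_{h+1}/\theta_h\lesssim\exp\Big(-\int_t^{t'}\delta\Big).
\end{gathered}
\end{equation}

\medskip\noindent
{\em Step 2. The projector varies slowly.} Call $s,s'\in B_{\nu,\lambda}$ {\em neighbours} if the values of $\rho$, and the norms at each of the four sections, agree at $s$ and $s'$ up to a factor $2$. We claim that then
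\begin{equation}\label{eq:slow}
|\pi(s)-\pi(s')|_{s,\gamma(s)}\lesssim w_\nu(s)^{-1}\qquad\text{for }\gamma\in\{\alpha_\nu,\beta_\nu\}.
\end{equation}

Take the singular values between $\gamma$ and $\beta_0$. At $s$ and $s'$ they agree up to a factor $4$. For $v\in V^-(s')$, the estimates \eqref{eq:dich} give
\[
|\pi(s)v|_{s,\gamma}\lesssim\frac{|v|_{s,\beta_0}}{\theta_h(s)}
\lesssim\frac{\theta_{h+1}(s')}{\theta_h(s)}\,|v|_{s,\gamma}
\lesssim w_\nu(s)^{-1}|v|_{s,\gamma}.
\]
Next take the singular values between $\alpha_0$ and $\gamma$. For $v\in V^+(s')$ we get
\[
|(1-\pi(s))v|_{s,\gamma}\lesssim\theta_{h+1}(s)\,|v|_{s,\alpha_0}
\lesssim\frac{\theta_{h+1}(s)}{\theta_h(s')}\,|v|_{s,\gamma}
\lesssim w_\nu(s)^{-1}|v|_{s,\gamma}.
\]
Now \eqref{eq:slow} follows from the identity
\[
\pi(s)-\pi(s')=\pi(s)(1-\pi(s'))-(1-\pi(s))\pi(s').
\]

\medskip\noindent
{\em Step 3. Constant subspaces.} For $J\subset\{1,\dots,n\}$ with $|J|=h$, let $m_J(s)$ be the corresponding principal minor of $\pi(s)$ in the basis $(e_i)$. Principal minors do not change when the basis vectors are rescaled. So we may compute both $m_J(s)$ and $m_J(s')$ in the basis normalized at $(s,\alpha_\nu(s))$. By \eqref{eq:slow}, there is an $N_1$ independent of $\nu$ and $\lambda$ such that, for $\nu\ge N_1$ and all neighbours $s,s'$,
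\[
|m_J(s)-m_J(s')|\le\rho(s)^{N_1-\nu}.
\]

Any two points of $B_{\nu,\lambda}$ are joined in that cell by a path taken from one definable family. The coordinates of its four images in $M$ are piecewise monotone, with a bounded number of pieces. Hence these images have length $O(R)$ inside $\{\rho\le R\}$. By \eqref{eq:lip}, the path can be cut into steps between neighbours so that only $O(R^{N_0+1})$ steps begin in $\{\rho\le R\}$. The oscillation of $m_J$ on $B_{\nu,\lambda}$ is therefore at most
\[
C\sum_{i\ge0}(3\cdot2^i)^{N_0+1+N_1-\nu},
\]
with $C$ independent of $\nu$ and $\lambda$. For large $\nu$ this is less than $2^{-n-1}$.

Since $\sum_Jm_J=\operatorname{tr}\bigwedge^h\pi=1$, for each $\lambda$ there is then a $J$ with $|m_J|\ge2^{-n-1}$ on all of $B_{\nu,\lambda}$. Let $L^+$ be the span of the $e_j$ with $j\in J$. By Cramer's rule, $|\pi(s)v|\gtrsim|v|$ along $\alpha_\nu$ for all $v\in L^+$. Thus $L^+$ is the graph of a map $X^+(s):V^+(s)\to V^-(s)$ whose norm is moderate along $\alpha_\nu$.

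The same argument applies to $1-\pi$ along $\beta_\nu$. It gives a subspace $L^-$, depending only on $\lambda$, which is the graph of a map $X^-(s):V^-(s)\to V^+(s)$ of moderate norm along $\beta_\nu$. By \eqref{eq:dich}, on $W_\nu$ we have
\begin{equation}\label{eq:graphs}
|X^+(s)|_{s,t}\lesssim\exp\Big(-\int_{\alpha_\nu}^t\delta\Big),\qquad
|X^-(s)|_{s,t}\lesssim\exp\Big(-\int_t^{\beta_\nu}\delta\Big).
\end{equation}
We now fix a $\nu$ which is large enough for all $a<r$.

\medskip\noindent
{\em Step 4. Constant projectors.} Given $\mu$, Proposition \ref{prop:margin} yields a sub-band $W'\in\uf$ of $W_\nu$ on which both integrals in \eqref{eq:graphs} are at least $\ell_\mu$. Put $X:=X^+\pi+X^-(1-\pi)$. For large $\mu$ the map $1+X$ is invertible, so $L=L^+\oplus L^-$. The projector onto $L^+$ along $L^-$ is
\[
\Pi_a=(1+X)\,\pi\,(1+X)^{-1}.
\]
It depends only on $\lambda$, and $|\Pi_a-\pi(s)|_{s,t}\lesssim w_\mu^{-1}$ on $W'_\lambda$. The implied weight is independent of $\mu$.

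Consequently $T:=\sum_{a<r}\Pi_a$ differs by $\lesssim w_\mu^{-1}$ from $\sum_a(r-a)\pi_a(s)$. The resolvent of the latter operator is moderate on the circles of radius $1/3$ around the integers. For large $\mu$, the Riesz projectors $Q_a$ of $T$ for the circles around $r-a$ therefore satisfy \eqref{eq:Q}. They have the same ranks as the $\pi_a(s)$, so their sum is $1$.

\medskip\noindent
{\em Step 5. The basis.} Let $v\in Q_aL$. By \eqref{eq:Q}, the norms of $v$ and $\pi_a(s)v$ agree up to a factor $2$ on the whole fibre of $W'$ over $s$. Hence $v$ has rate $g_a$.

Apply the induction hypothesis to the middle section of $W'$. After shrinking the base, we get for each $\lambda$ a basis $(e_i)$ which is $N$-orthogonal along that section, with $N$ independent of $\lambda$. Choose $J_a$ with $|J_a|=\operatorname{rank}Q_a$ such that the corresponding principal minor of $Q_a$ has modulus at least $2^{-n}$. For $v=\sum_{j\in J_a}c_je_j$ we have, along the section,
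\[
|Q_av|\gtrsim|v|\gtrsim\max_j|c_je_j|\gtrsim\max_j|c_jQ_ae_j| .
\]
All vectors of $Q_aL$ have the same rate. So the inequality between the outer terms holds on all of $W'_\lambda$. Since the $Q_a$ are moderate, the vectors $Q_ae_j$, for $1\le a\le r$ and $j\in J_a$, form the required basis.
\end{proof}

\subsection{Proof of the decomposition theorem}

We prove Proposition \ref{prop:param} by induction on $d$. The case $d=0$ is trivial, so let $d\ge1$.

Replace $Z$ by the graph of $\rho\circ f$, placing the new coordinate directly after $\lambda$, and take a cell decomposition. Cells whose fibres have dimension $<d$ are covered by the induction hypothesis. In each remaining cell, omit those coordinates after $\lambda$ which are functions of the preceding ones. Call the last remaining coordinate $t$ and the others $s$. Then either $\rho$ does not depend on $t$, or $t=\rho$ and $s=\lambda$.

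After subdividing, each coordinate $f_j$ of $f$ is $C^1$ and monotone in $t$. We replace $t$ by
\[
\frac t{\sqrt{1+t^2}}+\sum_j\pm f_j ,
\]
choosing the signs so that all terms are non-decreasing. After a further subdivision of the base, we have a band $W$. It is a level band with $\dim B_\lambda\le d-1$, or else $s=\lambda$.

We claim that every generic ultrafilter $\uf$ on $W$ contains a split sub-band. There are three cases.
\begin{itemize}
\item Suppose $\rho$ is bounded near $\uf$. Since $\rho$ is proper, some sub-band in $\uf$ maps into a compact subset of an open set on which $L$ is constant. Any fixed basis will do, with rate $0$.
\item Suppose $\rho$ is unbounded and $W$ is a level band. Then Lemma \ref{lem:key} applies.
\item Suppose $\rho$ is unbounded and $s=\lambda$. On each fibre of the sub-band of Proposition \ref{prop:fibre}, choose a point where $\rho$ is at most twice its infimum. Take bases of the $V_a(s)$ which are orthonormal at that point. By \eqref{eq:rate}, their union is $N$-orthogonal on the fibre, with $N$ independent of $s$.
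\end{itemize}

The space of ultrafilters is compact. Hence $W$ is covered by finitely many split sub-bands and a set with finite fibres over $B$. A compatible cell decomposition partitions $W$ into split sub-bands and graphs. We may arrange that the rates are continuous and of constant sign on the sub-bands. The induction hypothesis applies to the graphs. Transporting this partition back to $Z$ and refining it proves Proposition \ref{prop:param}. The same argument without parameters proves Theorem \ref{thm:dec}.\qed

\section{Global duality of the period pairing}\label{sec:glob}

The period pairing is induced by the composition
\[
\cA^\bullet(M)\longrightarrow C^\bullet_{\md}(M)\hookrightarrow\operatorname{Hom}(C_\bullet^{\rd}(M),\C).
\]
We show that both maps are quasi-isomorphisms.

\subsection{Forms and moderate cochains}

\begin{proposition}\label{prop:derham}
The integration map \eqref{eq:int} is a quasi-isomorphism.
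\end{proposition}

\begin{proof}
We follow Weil's proof of de Rham's theorem, keeping track of the estimates. By Section \ref{sec:chains}, we may regard cochains as linear forms on compactly supported chains.

The pull-back of $E$ to $\Omega$ is admissible. By means of $\pr$ and the inclusion of $M$, the map \eqref{eq:int} for $M$ is a retract of the one for $\Omega$. So we may assume $M=\Omega$.

Fix a large integer $A$. Intersect each shell $2^i\le\rho<2^{i+1}$ with the half-open cubes of a grid of mesh $2^{-iA}$. The non-empty intersections $D_j$ partition $\Omega$ and belong to one definable family. Let $\Omega_j$ be the open cube concentric with the grid cube of $D_j$ and of twice its size. For large $A$ the following hold.
\begin{itemize}
\item The closure of $\Omega_j$ lies in $\Omega$. By \eqref{eq:lip}, both $\rho$ and the norm of any flat section vary on $\Omega_j$ by a factor of at most $2$.
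\item The number of $\Omega_j$ meeting $\{\rho\le R\}$ is bounded by a power of $R$.
\item There is a smooth partition of unity $(\chi_j)$ subordinate to $(\Omega_j)$ whose derivatives of each order are bounded by a power of $\rho$, uniformly in $j$.
\end{itemize}

Form the \v Cech double complexes of this cover, for forms and for cochains. Admit only those families $(u_J)$ on the intersections $\Omega_J$ which satisfy the moderate estimates uniformly in $J$. The augmented \v Cech rows are exact, with contracting homotopies
\[
(hu)_J=\sum_j\chi_ju_{jJ}\qquad\text{and}\qquad(hu)_J(c)=\sum_ju_{jJ}(c\cap D_j)
\]
respectively. These preserve the estimates, since the number of terms is bounded by a power of $\rho$.

Each $\Omega_J$ is a box. Radial contraction to its centre gives a homotopy operator on forms and a cone operator on chains, both with uniform estimates. Hence, in both double complexes, the columns have cohomology only in degree $0$. There it consists of the uniformly moderate families of flat sections of $E$ over the $\Omega_J$, and integration induces the identity on it. The proposition follows.
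\end{proof}

\subsection{Moderate cochains and rapid decay chains}

The next statement holds on singular spaces as well.

\begin{theorem}\label{thm:cochain}
Let $Z$ be a locally closed definable set and $f:Z\to M$ a continuous definable map. Then $C_\bullet^{\rd}(Z)$ has finite-dimensional homology, and
\[
C^\bullet_{\md}(Z)\hookrightarrow\operatorname{Hom}(C_\bullet^{\rd}(Z),\C)
\]
is a quasi-isomorphism.
\end{theorem}

\begin{proof}
We argue by induction on $d=\dim Z$. For $d=0$ there is nothing to prove.

For a closed definable subset $Y\subset Z$ there is an exact sequence
\begin{equation}\label{eq:exact}
0\to C_\bullet^{\rd}(Y)\to C_\bullet^{\rd}(Z)\to C_\bullet^{\rd}(Z\smallsetminus Y)\to0 .
\end{equation}
In each degree it is split by the cutting operators, which are controlled. So it induces an exact sequence of moderate cochains too. If the assertion holds for two of the three spaces, it therefore holds for the third.

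In particular, we may add or remove closed subsets of dimension $<d$. Apply Theorem \ref{thm:dec}, and remove the closure of the lower-dimensional remainder and of the frontiers of the pieces. What is left is a topological disjoint union of parts of the pieces. This reduces us to the case where $Z$ is one of the bands of that theorem. The projections onto the lines $\C\ve_i$ of an $N$-orthogonal basis are controlled, so all our complexes split according to these lines.

\medskip\noindent
{\em Level bands.} Rescale the fibres so that $Z=B\times(0,1)$. The level sets of $\rho$ are compact, so $f$ extends continuously to each closed fibre. A definable map which is continuous on each fibre is continuous over the pieces of a finite definable partition of the base \cite[Ch.~6, \S2]{vdD}. After removing a closed subset of smaller dimension from $B$, we may thus assume that $f$ is continuous on $B\times[0,1]$. The basis and its estimates extend to this set.

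Consider a basis vector $\ve$ with rate $g\le0$. For $g\ge0$ one exchanges the two ends. We have $|\ve|_{s,t'}\lesssim|\ve|_{s,t}$ for $t\le t'$. On $B\times[0,1)$ consider the proper homotopy
\[
(\tau,s,t)\longmapsto(s,\,t+\tau(1-t)),\qquad0\le\tau<1 .
\]
Its prism operator on chains with coefficients in $\C\ve$ is controlled. Up to sign it is a contracting homotopy, since the end $\tau=1$ is absent. So the rapid decay chains and the moderate cochains of $B\times[0,1)$ with coefficients in $\C\ve$ are both acyclic.

By \eqref{eq:exact}, the assertion for $\C\ve$ on $B\times(0,1)$ is now equivalent to the assertion for $\C\ve$ on $B\times\{0\}$. The complexes in the latter are direct summands of those for $L$ on $B\times\{0\}$, to which the induction hypothesis applies.

\medskip\noindent
{\em Bands over a point.} On an interval where $\rho$ is bounded, $f$ extends to the end points and the preceding argument applies. There remains a half-line $[r_0,\infty)$ on which $r=\rho$ is a coordinate. A basis vector satisfies $|\ve(r)|\approx e^{G(r)}$ with $G'$ definable. By o-minimality, each function $G+\ell_N$ is eventually monotone.

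Suppose first that all of them are eventually decreasing. Then for each $N$ there are $N'$ and $C$ with
\[
\sup_{r'\ge r}w_N(r')|\ve(r')|\le C\,w_{N'}(r)|\ve(r)| .
\]
So $\{r\}\otimes\ve\mapsto(r,\infty)\otimes\ve$ is controlled. Up to sign it is a contracting homotopy, and both complexes are acyclic.

Otherwise some $G+\ell_N$ is eventually non-decreasing. Then all rapid decay chains with coefficients in $\C\ve$ have compact support, and the displayed estimate holds with the supremum taken over $r'\le r$. So $\{r\}\otimes\ve\mapsto(r_0,r)\otimes\ve$ is controlled. It contracts both complexes onto those of the point $r_0$.
\end{proof}

Proposition \ref{prop:derham}, together with Theorem \ref{thm:cochain} for $Z=M$, proves Theorem \ref{thm:main}.

\subsection{Algebraic connections}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
Embed complex projective space as a Nash submanifold of some $\R^m$. A semialgebraic tube makes $M=U^{\rm an}$ a gauged manifold with a Nash retraction. Choose a semialgebraic $C^1$-metric on $E$, and orthonormalize algebraic frames on a shrunken finite cover. By the \L ojasiewicz inequality the connection is admissible. For the same reason, $\rho$ and the inverse distance to $D$ are bounded by powers of each other near $D$. We are in case (A), and the two notions of rapid decay agree.

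Cutting chains along finite definable partitions shows that the sheaves in $\mathcal C^{\rd}_{\widetilde X}$ are fine. Since $\widetilde X$ is compact, it also shows that their global sections are the elements of $C_\bullet^{\rd}(M)$. Hence $\mathbb H^{-q}(\widetilde X,\mathcal C^{\rd}_{\widetilde X})=H_q^{\rd}(M;E^\vee,\nabla^\vee)$.

By GAGA and the Dolbeault lemma with moderate growth, $H^\bullet_{dR}(U;E,\nabla)\otimes_k\C$ is computed by the complex of $E$-valued $C^\infty$-forms all of whose derivatives have moderate growth; see \cite[II.1.1]{Sa} and \cite[\S\S2, 4]{H2}. This requires no goodness assumption. The proof of Proposition \ref{prop:derham} applies to this complex too, because the Nash retraction, the functions $\chi_j$ and the radial homotopy operators preserve moderate growth of all derivatives. So integration maps it quasi-isomorphically to $C^\bullet_{\md}(M)$, and Theorem \ref{thm:cochain} finishes the proof.
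\end{proof}

\appendix
\section{Differential equations along the fibres}

We keep the notation of Section \ref{sec:germs}. We write $a\preccurlyeq b$ for $a\in b\cO$, and $a\asymp b$ if also $b\preccurlyeq a$. We write $a\prec b$ if $a/b$ lies in the maximal ideal $\mathfrak m$ of $\cO$.

\subsection{Diagonalization modulo $\cI$}

The substitution $y=Gz$ turns the system $\partial_ty=Ay$ into $\partial_tz=G[A]z$, where
\[
G[A]:=G^{-1}AG-G^{-1}\partial_tG .
\]

\begin{lemma}\label{lem:diag}
For each $A\in M_n(\cP)$ there is a $G\in\GL_n(\cP)$ such that $G[A]$ is diagonal modulo $\cI$.
\end{lemma}

\begin{proof}
If $\cP\subset\cI$ we take $G=1$. Otherwise $\cI\subset w\cO$ for some $w\in\cP^\times$.

Let $\mathfrak n$ be the maximal ideal of $\cP$. For $x\in\mathfrak n$ and any $h\in\cP^\times$, property \eqref{eq:I} gives
\[
\partial_tx=\partial_t(h+x)-\partial_th\in h\cI .
\]
Since $h$ is arbitrary, $\partial_tx\in\mathfrak n$. Also $\partial_t\cP\subset\cP$ and $\mathfrak n\subset\cI$. It therefore suffices to solve the problem over the differential field $\cP/\mathfrak n$ and to lift $G$.

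This field is again the algebraic closure of a real closed field. We keep the letters $\cO$ and $\cI$ for the images in it. Now $\cI\ne0$, and
\[
\partial_tx\in x\cI\qquad\text{for every }x .
\]
In particular $G[A]\equiv G^{-1}AG$ modulo $\cI$ if $G$ is diagonal or lies in $\GL_n(\cO)$.

\medskip\noindent
{\em A bound for $G$.} Let $\sigma>0$ with $\sigma\notin\cI$ and $|A|\preccurlyeq\sigma$, and let $0<\mu\in\cI$. We claim that if some $G$ solves the problem for $A$, then there is a solution with
\begin{equation}\label{eq:cond}
|G|\preccurlyeq(\sigma/\mu)^n,\qquad|G^{-1}|\preccurlyeq1 .
\end{equation}

Write $G=U_1DU_2$ with $U_1,U_2$ unitary and $D=\operatorname{diag}(d_1\ge\dots\ge d_n)$. After multiplying by a scalar, $d_n=1$. The matrix $A':=U_1[A]$ satisfies $|A'|\preccurlyeq\sigma$, and $D^{-1}A'D$ is congruent modulo $\cI$ to a normal matrix $U_2\Delta U_2^{-1}$ with $\Delta$ diagonal.

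Suppose $d_l/d_{l+1}>\sigma/\mu$, and divide the matrices into blocks after the $l$-th row and column. The upper right block of $D^{-1}A'D$ is $\preccurlyeq\mu$, so it lies in $\cI$. The two off-diagonal blocks of a normal matrix have the same Hilbert--Schmidt norm. Hence the lower left block lies in $\cI$ too.

Now divide $d_1,\dots,d_l$ by a common factor so that $d_l/d_{l+1}=\sigma/\mu$. The upper right block stays $\preccurlyeq\mu$, the lower left block decreases, and the diagonal blocks do not change. So the congruence persists. Doing this for all $l$ proves the claim.

\medskip\noindent
{\em Existence of $G$.} We argue by induction on $n$, the case $n=1$ being trivial. Subtracting a scalar matrix, we may assume $\operatorname{tr}A=0$.

Suppose the differential module defined by $\nabla_t=\partial_t-A$ is reducible. Make $A$ block triangular and apply the induction hypothesis to the diagonal blocks. Rescaling the basis vectors of one block by a common factor then brings the off-diagonal block into $\cI$.

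Otherwise any non-zero vector $v$ is cyclic. Write $\nabla_t^nv=\sum_{j=1}^nc_j\nabla_t^{n-j}v$. Put $\sigma:=\max_j|c_j|^{1/j}$, which is non-zero by irreducibility. In the basis $\sigma^{-j}\nabla_t^jv$, $0\le j<n$, the system has a matrix $A_1\equiv-\sigma C$ modulo $\cI$. Here $C\in M_n(\cO)$ is a companion matrix whose reduction modulo $\mathfrak m$ is not nilpotent. If $\sigma\in\cI$ we are done.

If not, then $\cI\subset\sigma\mathfrak m$. A change of basis alters the trace by a logarithmic derivative, so $\operatorname{tr}A_1\in\cI$. Thus the reduction of $A_1/\sigma$ has trace zero and is not nilpotent. It has at least two distinct eigenvalues. The characteristic polynomial of $A_1/\sigma$ therefore splits over $\cO$ into two non-constant factors with coprime reductions. After a change of basis in $\GL_n(\cO)$ we get
\[
A_1=A_0+R .
\]
Here $A_0$ has two diagonal blocks, the reductions of the blocks of $A_0/\sigma$ have disjoint spectra, and $R$ is block off-diagonal with entries in $\cI$.

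The equation $A_0X-XA_0=-R$ has a block off-diagonal solution with $|X|\preccurlyeq|R|/\sigma$. For this $X$,
\[
(1+X)[A_1]=A_0+(1+X)^{-1}(RX-\partial_tX),
\]
and the last term has entries in $(|R|/\sigma)\,\cI$. After $n$ such steps, the off-diagonal blocks are $\preccurlyeq\mu(\mu/\sigma)^n$ for some $0<\mu\in\cI$. Finally, apply the induction hypothesis to the two diagonal blocks, using solutions which satisfy \eqref{eq:cond}. The off-diagonal blocks then remain $\preccurlyeq\mu$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fibre}}

Near $\uf$, the map $f$ takes values in the domain of one of the given orthonormal frames. In that frame the elements of $L$ are the solutions of a system $\partial_ty=Ay$ with $A\in M_n(\cP)$. Lemma \ref{lem:diag} transforms it into
\[
\partial_tz=(\Delta+R)z,\qquad|z|\approx|y|,
\]
with $\Delta$ diagonal and $R\in M_n(\cI)$. The matrix $\Delta$ is moderate; if $\cP\subset\cI$ we take $\Delta=0$.

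Order the diagonal entries by decreasing real part. Whenever real parts are congruent modulo $\cI$, make them equal by moving the differences into $R$. Let $g_1>\dots>g_r$ be the distinct real parts which remain, and let $b\in\cI$ be the operator norm of $R$. Since $g_a-g_{a+1}\notin\cI$, there is a sub-band in $\uf$ on which all data are continuous and
\[
g_a-g_{a+1}>4b,\qquad\exp\int_{\alpha(s)}^tb\lesssim1 .
\]

Fix $s$ and $a<r$. Write $z=(z_+,z_-)$, where $z_+$ collects the coordinates belonging to $g_1,\dots,g_a$. Along a solution,
\begin{equation}\label{eq:cone}
\partial_t\log|z_+|\ge g_a-b\,\frac{|z|}{|z_+|},\qquad
\partial_t\log|z_-|\le g_{a+1}+b\,\frac{|z|}{|z_-|}.
\end{equation}
So $|z_+|/|z_-|$ is strictly increasing whenever it equals $2$ or $1/2$. Hence the cone $|z_+|\ge2|z_-|$ is invariant for increasing $t$, and the cone $|z_-|\ge2|z_+|$ is invariant for decreasing $t$.

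Let $F_a$ be a limit, as $t_0\to\alpha(s)$, of the spaces of solutions with $z_-(t_0)=0$. Let $F'_a$ be a limit, as $t_1\to\beta(s)$, of the spaces of solutions with $z_+(t_1)=0$. We use the same subsequences for all $a$, so that the $F_a$ increase and the $F'_a$ decrease. On the whole fibre, $F_a$ lies in the first cone and $F'_a$ in the second. Thus $L=F_a\oplus F'_a$, and the projectors are bounded in the norm $|z|$ by an absolute constant.

Put $F_r=F'_0=L$ and $V_a(s):=F_a\cap F'_{a-1}$. These spaces decompose $L$, with moderate projectors. For a solution in $V_a(s)$, use the first inequality of \eqref{eq:cone} for the index $a$ and the second for the index $a-1$; at the extreme indices read $z_+=z$ or $z_-=z$. This gives
\[
\Big|\log\frac{|z(t')|}{|z(t)|}-\int_t^{t'}g_a\Big|\le\log2+2\int_t^{t'}b ,
\]
which implies \eqref{eq:rate}.\qed

\subsection{Proof of Proposition \ref{prop:margin}}

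The primitive of $g$ in $t$ need not be definable, so we look for a definable substitute. The method is a version with parameters of asymptotic integration in Hardy fields of finite rank \cite{Ro}.

All germs are now real. Let $K_0$ be the field of germs depending only on $s$. It contains $\log\rho$, $\kappa$ and the $\ell_\nu$, since we are on a level band. Call a germ $H$ {\bf wide} if $H\notin K_0+\cO$. Then
\begin{equation}\label{eq:wide}
\partial_th\prec\partial_tH\qquad\text{if $h$ is bounded and $H$ is wide.}
\end{equation}
Indeed, otherwise $|\partial_tH|\le C|\partial_th|$ on a sub-band where $h$ is bounded and monotone in $t$. There $H$ stays within bounded distance of its value on the middle section.

It suffices to find wide germs $H^{(\nu)}$, from one definable family, such that
\begin{equation}\label{eq:suff}
g\ge\ell_\nu\,|\partial_tH^{(\nu)}|\qquad\text{near }\uf .
\end{equation}
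To see this, take a cell decomposition with $\nu$ as a parameter. It provides sub-bands of $W_0$ in $\uf$, from one definable family, on which \eqref{eq:suff} holds and $H^{(\nu)}$ is $C^1$ and monotone in $t$. The limits of $H^{(\nu)}$ at the two ends of the fibres are finite, and define elements of $K_0$. Since $H^{(\nu)}$ is wide, the set where it differs from both limits by more than $1$ belongs to $\uf$. After a subdivision of the base, this set is the required $W_\nu$.

Condition \eqref{eq:suff} can be met in each of the following two situations.
\begin{itemize}
\item[(i)] $g\asymp\partial_tH$ for some $H$. Multiply $H$ by a constant so that $g\ge|\partial_tH|$, and take $H^{(\nu)}=H/\ell_\nu$. This germ is wide, since otherwise $g\in\cI$ by \eqref{eq:I}.
\item[(ii)] There is a wide $H$ such that, for every $\nu$, we have $g\ge\ell_\nu|\partial_tH|$ near $\uf$. Take $H^{(\nu)}=H$.
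\end{itemize}

Assume that neither situation occurs. Put $\ell:=\log\rho$ and $H_{-1}:=t$. Define $a_j$ and $H_j$ for $j\ge0$ by
\begin{equation}\label{eq:rec}
g=\ell\,a_j\,|\partial_tH_{j-1}|,\qquad H_j:=\log a_j .
\end{equation}
If $H_j$ were not wide, then $a_j\asymp c$ for some $c\in K_0$. This would give $g\asymp\partial_t(\ell cH_{j-1})$, which is (i). So every $H_j$ with $j\ge0$ is wide, and the recursion never stops. We derive a contradiction in each of the two cases.

\medskip\noindent
{\em The case {\rm(A)}.} By \eqref{eq:rec},
\[
\partial_t(\ell a_{j+1})=\pm\,g\,\frac{\partial_tH_{j+1}}{\partial_tH_j}.
\]
Since (i) fails, we never have $\partial_tH_{j+1}\asymp\partial_tH_j$.

Suppose $\partial_tH_j\prec\partial_tH_{j+1}$ for some $j\ge0$. Then $x:=|\partial_tH_j/\partial_tH_{j+1}|$ is bounded. By \eqref{eq:wide} we have $\partial_tx\prec\partial_tH_j$, that is, $\partial_t\log x\prec\partial_tH_{j+1}$. But $H_{j+2}=H_{j+1}+\log x$, so $\partial_tH_{j+2}\asymp\partial_tH_{j+1}$, which we have excluded. Therefore
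\[
\partial_tH_0\succ\partial_tH_1\succ\partial_tH_2\succ\cdots
\]
By \eqref{eq:wide}, no non-trivial real linear combination of $H_0,H_1,\dots$ lies in $K_0+\cO$. So the valuations of the $a_j$ are linearly independent modulo the value group of $K_0$, over the field of exponents of $\cS_0$.

We now use two known results.
\begin{itemize}
\item Every $\cS$-definable function is piecewise a composition of $\cS_0$-definable functions, $\exp$ and $\log$ \cite{DS}.
\item Let $K_0\subset K_1$ be elementary extensions of the polynomially bounded structure $\cS_0$, valued by the convex hull of $\R$. Suppose $K_1$ is the $\cS_0$-definable closure of $K_0$ and finitely many elements. Then the quotient of their value groups has finite dimension over the field of exponents. This is the valuation inequality \cite[\S5]{vdD2}.
\end{itemize}

Near $\uf$, write $g$ as a composition as in the first result. Let $K_1$ be the closure, under $\cS_0$-definable functions, of $K_0$, of $t$, and of the finitely many intermediate germs of this composition. By the chain rule and $C^1$-cell decomposition in $\cS_0$, the field $K_1$ is stable under $\partial_t$. It contains all the $a_j$, because $a_0=g/\ell$ and $a_{j+1}=a_0a_j/|\partial_ta_j|$. This contradicts the second result.

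\medskip\noindent
{\em The case {\rm(B)}.} Since (ii) fails, for each $j\ge0$ there is an $N$ with $a_{j+1}\le N\kappa^N$.

Suppose $|H_j|\le R$ with $1\le R\in K_0$. Then $a_{j+1}\ge1/R$, for otherwise $g\le|\partial_t(\ell H_j/R)|$ would lie in $\cI$. Hence
\[
|H_{j+1}|\le\log R+O(\kappa).
\]
As $g$ is moderate and not in $\cI$, we have $\rho^{-2}\le g\le w_N$ for some $N$. So $|H_0|$ is bounded by a power of $\log\rho$. By induction, $|H_j|=O(\log^{[j+1]}\rho+\kappa)$ for $j\ge1$. In particular $|H_e|=O(\kappa)$. But then
\[
g=\ell\,a_{e+1}|\partial_tH_e|\le\big|\partial_t\big(N\kappa^N\ell\,H_e\big)\big|
\]
lies in $\cI$ by \eqref{eq:I}. This contradiction completes the proof.\qed

\begin{thebibliography}{KNPS}
\small
\bibitem[AG]{AG} A.~Aizenbud, D.~Gourevitch, {\em De-Rham theorem and Shapiro lemma for Schwartz functions on Nash manifolds}, arXiv:0802.3305.
\bibitem[BE]{BE} S.~Bloch, H.~Esnault, {\em Homology for irregular connections}, J. Th\'eor. Nombres Bordeaux 16 (2004).
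\bibitem[CHH]{CHH} J.~Commelin, P.~Habegger, A.~Huber, {\em Exponential periods and o-minimality}, arXiv:2007.08280.
\bibitem[DK]{DK} A.~D'Agnolo, M.~Kashiwara, {\em Riemann--Hilbert correspondence for holonomic D-modules}, Publ. Math. IH\'ES 123 (2016).
\bibitem[De]{De} P.~Deligne, {\em \'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem[vdD1]{vdD} L.~van den Dries, {\em Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem[vdD2]{vdD2} L.~van den Dries, {\em $T$-convexity and tame extensions II}, J. Symbolic Logic 62 (1997).
\bibitem[DS]{DS} L.~van den Dries, P.~Speissegger, {\em The field of reals with multisummable series and the exponential function}, Proc. London Math. Soc. 81 (2000).
\bibitem[FSY]{FSY} J.~Fres\'an, C.~Sabbah, J.-D.~Yu, {\em Quadratic relations between periods of connections}, arXiv:2005.11525.
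\bibitem[HH]{HH} B.~Hepler, A.~Hohl, {\em Moderate growth and rapid decay nearby cycles via enhanced ind-sheaves}, arXiv:2206.06095.
\bibitem[H1]{H1} M.~Hien, {\em Periods for irregular singular connections on surfaces}, Math. Ann. 337 (2007); arXiv:math/0609439.
\bibitem[H2]{H2} M.~Hien, {\em Periods for flat algebraic connections}, Invent. Math. 178 (2009); arXiv:0803.3463 (section numbers refer to the arXiv version).
\bibitem[Hu]{Hu} A.~Huber, {\em The period isomorphism in tame geometry}, arXiv:2204.01402.
\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, {\em Sheaves on manifolds}, Springer, 1990.
\bibitem[KNPS]{KNPS} L.~Katzarkov, A.~Noll, P.~Pandit, C.~Simpson, {\em Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).
\bibitem[Ke]{Ke} K.~Kedlaya, {\em Good formal structures for flat meromorphic connections}, I: Duke Math. J. 154 (2010); II: J. Amer. Math. Soc. 24 (2011).
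\bibitem[Le]{Le} N.~Levinson, {\em The asymptotic nature of solutions of linear systems of differential equations}, Duke Math. J. 15 (1948).
\bibitem[Mo]{Mo} T.~Mochizuki, {\em Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).
\bibitem[Ro]{Ro} M.~Rosenlicht, {\em The rank of a Hardy field}, Trans. Amer. Math. Soc. 280 (1983).
\bibitem[Sa]{Sa} C.~Sabbah, {\em \'Equations diff\'erentielles \`a points singuliers irr\'eguliers et ph\'enom\`ene de Stokes en dimension 2}, Ast\'erisque 263 (2000).
\bibitem[Sn]{Sn} B.~Snodgrass, {\em Periods of $E$-operators}, arXiv:2608.06005.
\bibitem[Sp]{Sp} P.~Speissegger, {\em The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. 508 (1999).
\bibitem[Wh]{Wh} H.~Whitney, {\em Geometric integration theory}, Princeton University Press, 1957.
\end{thebibliography}

\end{document}
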